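\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{maintheorem}{Theorem \ref{main}}
\newtheorem*{maincorollary}{Corollary \ref{corAH}}
\newtheorem*{secondtheorem}{Theorem \ref{second}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Ultrapowers of coarsely equivalent superreflexive spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ribe proved in 1976 that uniformly homeomorphic Banach spaces are crudely finitely representable in each other. In 1982, Heinrich and Mankiewicz showed that such spaces have Lipschitz isomorphic ultrapowers, and left open whether they have linearly isomorphic ultrapowers. We solve this problem for superreflexive spaces: coarsely equivalent superreflexive spaces have linearly isomorphic ultrapowers, with no loss in the constants. The method also shows that $\ell_p\oplus\ell_2$ is not uniformly homeomorphic to Rosenthal's space $X_p$, and that it is determined by its uniform structure among the spaces with an unconditional basis.
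\end{abstract}

\maketitle

\section{Introduction.}\label{SectionIntro}

M. Ribe showed in \cite{Ribe1976} that uniformly homeomorphic Banach spaces have, up to a constant, the same finite-dimensional subspaces. Such spaces need not be isomorphic \cite{Ribe1984}, even if they are separable and uniformly convex \cite{AL}. According to the recent preprint \cite{OpenAI}, Lipschitz isomorphic separable spaces need not be isomorphic either. So a strengthening of Ribe's theorem should be sought at the level of ultrapowers. This point of view is due to S. Heinrich and P. Mankiewicz, who proved the following (see \cite{HM}, and also \cite[Chapters 7 and 10]{BL}).

\begin{thm}\label{ThmHM}\textbf{(S. Heinrich and P. Mankiewicz, 1982)}
Uniformly homeomorphic Banach spaces $X$ and $Y$ have Lipschitz isomorphic ultrapowers. If $X$ is also separable and superreflexive, then each of the two spaces is isomorphic to a complemented subspace of an ultrapower of the other.
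\end{thm}

Complemented embeddings in both directions yield an isomorphism when Pe\l czy\'nski's decomposition method applies, for instance when the spaces are isomorphic to their squares. Without a hypothesis of this kind, the following problem was left open by \cite{HM}. To the best of our knowledge, it has remained open even for superreflexive spaces.

\begin{problem}\label{ProbHM}
Do uniformly homeomorphic Banach spaces have linearly isomorphic ultrapowers?
\end{problem}

The closest later results known to us are one-sided. S. Bates, W. B. Johnson, J. Lindenstrauss, D. Preiss and G. Schechtman proved in \cite{BJLPS} that a uniform quotient of a superreflexive space is a linear quotient of one of its ultrapowers. Johnson, B. Maurey and Schechtman proved in \cite{JMS} that an operator between finite-dimensional spaces which has a Lipschitz factorization through $Y$ has a linear factorization through $L_p([0,1],Y)$.

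We work with a relation weaker than uniform homeomorphism. A pair of maps $f\colon X\to Y$ and $g\colon Y\to X$ is an \emph{$(L_1,L_2)$-equivalence} if
\begin{equation}\label{equivalence}
\begin{aligned}
\|f(x)-f(x')\|&\leq L_1\|x-x'\|+1, &\qquad \|g(f(x))-x\|&\leq 1,\\
\|g(y)-g(y')\|&\leq L_2\|y-y'\|+1, &\qquad \|f(g(y))-y\|&\leq 1,
\end{aligned}
\end{equation}
for all $x,x'\in X$ and $y,y'\in Y$. The spaces are \emph{coarsely equivalent} if such a pair exists. Our main result settles Problem \ref{ProbHM} for all superreflexive spaces.

\begin{thm}\label{main}
Let $X$ be a superreflexive Banach space and let $Y$ be a Banach space which is coarsely equivalent to $X$, by an $(L_1,L_2)$-equivalence. Then there are an ultrafilter $\U$ and a linear isomorphism $T$ from $X_\U$ onto $Y_\U$ with $\|T\|\leq L_1$ and $\|T^{-1}\|\leq L_2$.
\end{thm}

We do not solve Problem \ref{ProbHM} for spaces which are not superreflexive (see Remark \ref{RemSharp}).

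Theorem \ref{main} has consequences for separable spaces. A Banach space is \emph{asymptotically Hilbertian} if there is $K$ such that, for every $n\in\N$, it has a closed subspace of finite codimension whose $n$-dimensional subspaces are all $K$-isomorphic to $\ell_2^n$. Every weak Hilbert space has this property (see \cite[Chapter 14]{Pisier}).

\begin{cor}\label{corAH}
Let $X$ be a separable asymptotically Hilbertian space. If $Y$ is coarsely equivalent to $X$, then $Y\oplus\ell_2$ is isomorphic to $X\oplus \ell_2$. Moreover, every Banach space which is Lipschitz isomorphic to $X\oplus\ell_2$ is linearly isomorphic to it.
\end{cor}

For the $2$-convexified Tsirelson space $T^{(2)}$, the first assertion is contained in the work of Johnson, Lindenstrauss and Schechtman \cite{JLS}. They also showed that $T^{(2)}$ and $T^{(2)}\oplus\ell_2$ are uniformly homeomorphic, so the summand $\ell_2$ cannot be dropped.

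Our second theorem concerns another problem from the same circle. By \cite{JLS} and the work of N. Kalton and N. L. Randrianarivony \cite{KR}, a finite sum $\ell_{p_1}\oplus\dots\oplus\ell_{p_n}$ with $1<p_i<\infty$ is determined by its uniform structure, provided that no $p_i$ equals $2$. These papers leave the following open.

\begin{problem}\label{ProbSum}
Let $p\in(1,\infty)\setminus\{2\}$. Is every Banach space which is uniformly homeomorphic to $\ell_p\oplus\ell_2$ isomorphic to it?
\end{problem}

The natural candidate for a counterexample is the space $X_p$ of H. Rosenthal \cite{Rosenthal}. For $p>2$, each of $X_p$ and $\ell_p\oplus\ell_2$ embeds linearly into the other, so no obstruction to embeddings can tell them apart. We exclude this candidate and obtain a partial answer to Problem \ref{ProbSum}.

\begin{thm}\label{second}
Let $p\in(1,\infty)\setminus\{2\}$ and let $X$ be coarsely equivalent to $\ell_p\oplus\ell_2$. Then $X$ has no complemented subspace isomorphic to $X_p$. If $X$ has an unconditional basis, then $X$ is isomorphic to $\ell_p\oplus\ell_2$.
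\end{thm}

Our method resembles the idea on which B. M. Braga and A. Swift base their study of superstable spaces: a coarse map can be made translation-invariant, with the same moduli, by taking a limit of its translates in an ultrapower. In \cite[Theorem 3.1]{BS}, they average the translates $f(\cdot+z)-f(z)$ of a coarse map $f\colon X\to Y$. This gives a map $F$ into an ultrapower of $\ell_1(Y)$ with $\|F(x)-F(y)\|=\|F(x-y)\|$. Averaging destroys surjectivity, whereas we make an extremal choice among the rescaled translates. The resulting map remains invertible, and we can then treat it and its inverse alternately.

The use of extremal difference quotients together with uniform convexity is classical (see \cite{BL}). Our argument is also related to the theorem of \cite{BJLPS} on affine approximation of Lipschitz maps, in which one of the two spaces is superreflexive and the other is finite-dimensional.

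The paper is organized as follows. Section \ref{SectionBackground} lists the known results that we use. In Section \ref{SectionEquivariant}, we make Lipschitz maps commute with translations, and in Section \ref{SectionMain} we deduce Theorem \ref{main} and Corollary \ref{corAH}. Section \ref{SectionSlopes} gives a version of the invariance argument which takes place inside the original space. It is applied to weakly null sequences in Section \ref{SectionSum}, where Theorem \ref{second} is proved.

\section{Preliminaries.}\label{SectionBackground}

All Banach spaces are real. We write $B(x,r)$ for a closed ball and $B_X$ for the closed unit ball of $X$.

Our definition of coarse equivalence agrees with the usual one. Indeed, a coarse map between Banach spaces is Lipschitz up to an additive constant. So a coarse equivalence $f$ and its coarse inverse $g$ satisfy \eqref{equivalence} once they are replaced by $\theta^{-1}f(\theta\,\cdot)$ and $\theta^{-1}g(\theta\,\cdot)$, for $\theta$ large. This applies in particular to uniform homeomorphisms.

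\subsection{Ultrapowers.}\label{SubsectionUltra}

Let $\U$ be an ultrafilter on a set $I$. The ultrapower $X_\U$ consists of the bounded families $(x_i)_{i\in I}$ in $X$, modulo the null space of the seminorm $\lim_{i,\U}\|x_i\|$. We regard $X$ as the subspace of constant families. If $\V$ is an ultrafilter on $J$, then $(X_\U)_\V$ is canonically identified with the ultrapower of $X$ along the product ultrafilter on $J\times I$.

If $(f,g)$ is an $(L_1,L_2)$-equivalence and $\U$ is a nonprincipal ultrafilter on $\N$, then
\begin{equation}\label{cone}
F\big((x_n)_n\big)=\big(f(nx_n)/n\big)_n
\end{equation}
defines a bijection $F\colon X_\U\to Y_\U$, whose inverse is obtained from $g$ in the same way. We have $F(0)=0$, $\Lip(F)\leq L_1$ and $\Lip(F^{-1})\leq L_2$. The proofs in \cite{HM} of Ribe's theorem and of Theorem \ref{ThmHM} use only this map, so both results hold for coarse equivalences. In particular, a space which is coarsely equivalent to a superreflexive space is superreflexive.

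A superreflexive space has an equivalent uniformly convex norm \cite{Enflo}, and ultrapowers of uniformly convex spaces are uniformly convex.

We write $X\equiv Y$ if $X$ and $Y$ are elementarily equivalent in the model theory of Banach spaces. All we need to know about $\equiv$ is that it is an equivalence relation with the properties below. They are the Banach space forms of the Keisler--Shelah theorem, \L o\'s's theorem and the theorem on elementary chains (see \cite{HI} or \cite{BBHU}).

\begin{thm}\label{ThmKS}
The following hold for all Banach spaces.
\begin{enumerate}[(i)]
\item If $X\equiv Y$, then $X_\U$ and $Y_\U$ are linearly isometric for some ultrafilter $\U$.
\item $X\equiv X_\U$ for every ultrafilter $\U$.
\item If $X_0\subseteq X_1\subseteq\dots$, where each $X_{n+1}$ is an ultrapower of $X_n$, and $X_\infty$ is the completion of $\bigcup_nX_n$, then $X_\infty\equiv X_0$.
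\end{enumerate}
\end{thm}

\subsection{Fr\'echet derivatives.}

We use the differentiability theorem of \cite{Preiss} together with its mean value estimate. It holds in all Asplund spaces, separable or not.

\begin{thm}\label{ThmPreiss}\textbf{(D. Preiss, 1990)}
Let $Z$ be a reflexive Banach space, $h\colon Z\to\R$ a Lipschitz function, $u\in Z$ and $\eta>0$. Every open convex set containing $0$ and $u$ contains a point $v$ at which $h$ is Fr\'echet differentiable and
\[h'(v)u>h(u)-h(0)-\eta.\]
\end{thm}

\subsection{Small subspaces of $L_p$.}\label{SubsectionXp}

This subsection is needed only in Section \ref{SectionSum}. For $q\in(2,\infty)$, Rosenthal's space $X_q$ is, up to isomorphism, the space of arrays $(c_{k,n})_{k,n\in\N}$ for which the norm
\[\max\Big\{\Big(\sum_{k,n}|c_{k,n}|^q\Big)^{1/q},\ \Big(\sum_{k,n}k^{-2}|c_{k,n}|^2\Big)^{1/2}\Big\}\]
is finite (see \cite{Rosenthal}). If $p$ is the exponent conjugate to $q$, then $X_p$ is defined as $X_q^*$. The unit vectors $e_{k,n}\in X_q$ and their biorthogonal functionals $e_{k,n}^*$ have norm one, and both are weakly null as $n\to\infty$. For all $n_1<\dots<n_N$ and all signs $\eps_j$,
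\begin{equation}\label{Xq}
\Big\|\sum_{j=1}^N\eps_je_{k,n_j}\Big\|=\max\{N^{1/q},N^{1/2}/k\},\qquad \Big\|\sum_{j=1}^N\eps_je^*_{k,n_j}\Big\|\leq kN^{1/2}.
\end{equation}

\begin{thm}\label{ThmSmall}
Let $q\in(2,\infty)$ and $p\in(1,\infty)\setminus\{2\}$.
\begin{enumerate}[(i)]
\item \emph{(Haydon, Odell and Schlumprecht \cite{HOS})} A subspace of $L_q$ either embeds isomorphically into $\ell_q\oplus\ell_2$, or contains a copy of $\ell_q(\ell_2)$ which is complemented in $L_q$.
\item \emph{(Johnson and Odell \cite{JO})} If an infinite-dimensional complemented subspace of $L_q$ has an unconditional basis and embeds isomorphically into $\ell_q\oplus\ell_2$, then it is isomorphic to $\ell_2$, $\ell_q$, $\ell_q\oplus\ell_2$ or $X_q$.
\item \emph{(Kalton and Randrianarivony \cite{KR})} There is no coarse Lipschitz embedding of $\ell_p(\ell_2)$ into $\ell_p\oplus\ell_2$, of $\ell_2$ into $\ell_p$, or of $\ell_p$ into $\ell_2$.
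\end{enumerate}
\end{thm}

Here a \emph{coarse Lipschitz embedding} is a map which is bi-Lipschitz up to additive constants. Both maps in \eqref{equivalence} are of this kind.

\section{Making Lipschitz maps ``equivariant''.}\label{SectionEquivariant}

Given a Lipschitz map $F\colon X\to Y$ between Banach spaces, $z\in X$ and $r>0$, consider the rescaled translate
\[F_{z,r}(x)=\frac{F(z+rx)-F(z)}{r}.\]
It has the same Lipschitz constant as $F$ and vanishes at $0$.

\begin{defi}
Let $F\colon X\to Y$ be a Lipschitz map with $F(0)=0$. A \emph{blow-up} of $F$ is a map $F'\colon X_\U\to Y_\U$ of the form
\[F'\big((x_i)_{i\in I}\big)=\big(F_{z_i,r_i}(x_i)\big)_{i\in I},\]
where $\U$ is an ultrafilter on a set $I$, $z_i\in X$ and $r_i>0$. The \emph{space of equivariance} of $F$ is
\[E(F)=\{e\in X\mid F(x+te)=F(x)+tF(e)\text{ for all }x\in X\text{ and }t\in\R\}.\]
\end{defi}

The set $E(F)$ is a linear subspace of $X$ on which $F$ is linear. If $F$ is a bi-Lipschitz bijection and $e\in E(F)$, then $F^{-1}(y+tF(e))=F^{-1}(y)+te$ for all $y$ and $t$. By symmetry,
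\begin{equation}\label{inverseE}
F(E(F))=E(F^{-1}).
\end{equation}

The aim of this section is the following counterpart of \cite[Theorem 3.1]{BS}.

\begin{thm}\label{ThmEquivariant}
Let $X$ and $Y$ be superreflexive and let $F\colon X\to Y$ be a Lipschitz map with $F(0)=0$. Then $F$ has a blow-up $F'\colon X_\U\to Y_\U$ with $X\subseteq E(F')$.
\end{thm}

It is essential that the identity $F'(x+e)=F'(x)+F'(e)$ is obtained for all $x\in X_\U$, and not only for $x\in X$. This is what allows it to survive further blow-ups, wherever they are centered.

\begin{lemma}\label{LemmaBlowup}
Let $F'$ be a blow-up of $F$.
\begin{enumerate}[(i)]
\item $\Lip(F')\leq\Lip(F)$. If $F$ is a bi-Lipschitz bijection, then so is $F'$, and $(F')^{-1}$ is a blow-up of $F^{-1}$.
\item $E(F)\subseteq E(F')$, and $F'$ agrees with $F$ on $E(F)$.
\item Every blow-up of $F'$ is a blow-up of $F$.
\end{enumerate}
\end{lemma}

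\begin{proof}
The Lipschitz bound is clear, and the rest of (i) follows from $(F_{z,r})^{-1}=(F^{-1})_{F(z),r}$. If $e\in E(F)$, then $F_{z,r}(x+te)=F_{z,r}(x)+tF(e)$ for all $z$ and $r$, which gives (ii).

For (iii), let $F'$ be given by $(z_i,r_i)_{i\in I}$, and let $F''$ be the blow-up of $F'$ given by $(z'_j,r'_j)_{j\in J}$, where $z'_j=(z'_{j,i})_{i\in I}$. We have $(F_{z,r})_{z',r'}=F_{z+rz',rr'}$. Hence $F''$ is the blow-up of $F$ given by the product ultrafilter and the pairs $(z_i+r_iz'_{j,i},r_ir'_j)$.
\end{proof}

\begin{lemma}\label{LemmaOneDirection}
Let $X$, $Y$ and $F$ be as in Theorem \ref{ThmEquivariant}. For every $e\in X$, there is a blow-up $F'$ of $F$ with $e\in E(F')$.
\end{lemma}

\begin{proof}
The statement is not affected by renorming, so we may assume that $Y$ is uniformly convex. Let
\[m=\sup\{\|F_{z,r}(e)\|\mid z\in X,\ r>0\}<\infty.\]
If $m=0$, then $e\in E(F)$ and any blow-up will do. Assume that $m>0$. The inequality
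\begin{equation}\label{upper}
\|G(x+te)-G(x)\|\leq m|t|\qquad\text{for all }x\text{ and }t
\end{equation}
holds for every $G=F_{z,r}$, and therefore for every blow-up $G$ of $F$.

Fix a nonprincipal ultrafilter $\U$ on $\N$. Choose $z_n$ and $r_n$ with $\|F_{z_n,r_n}(e)\|\to m$, and let $G\colon X_\U\to Y_\U$ be the corresponding blow-up. The vector $w=G(e)$ has norm $m$. Pick $\varphi\in (Y_\U)^*$ of norm one with $\varphi(w)=m$, and let $h=\varphi\circ G$. Then $h(e)-h(0)=m$.

As $X_\U$ is reflexive, Theorem \ref{ThmPreiss} gives points $v_n\in X_\U$ at which $h$ has a Fr\'echet derivative $\xi_n$ with $\xi_n(e)>m-1/n$. By \eqref{upper}, we also have $\xi_n(e)\leq m$. Fr\'echet differentiability allows us to choose $s_n>0$ such that
\[|h_{v_n,s_n}(x)-\xi_n(x)|\leq 1/n\qquad\text{for all }x\in X_\U\text{ with }\|x\|\leq n.\]
Let $F'\colon (X_\U)_\U\to(Y_\U)_\U$ be the blow-up of $G$ given by $(v_n,s_n)_n$. It is a blow-up of $F$, by Lemma \ref{LemmaBlowup}(iii).

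The functional $\Phi((y_n)_n)=\lim_{n,\U}\varphi(y_n)$ on $(Y_\U)_\U$ has norm one, and $\Phi(F'(x))=\lim_{n,\U}\xi_n(x_n)$ for every $x=(x_n)_n\in (X_\U)_\U$. So, for every $x$ and every $t\neq0$, the vector
\[y=\frac{F'(x+te)-F'(x)}{t}\]
satisfies $\Phi(y)=\lim_{n,\U}\xi_n(e)=m$. By \eqref{upper}, it also satisfies $\|y\|\leq m$. The vector $w$ has the same two properties and $(Y_\U)_\U$ is strictly convex, so $y=w$. Taking $x=0$ and $t=1$ shows that $w=F'(e)$. Thus $e\in E(F')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmEquivariant}]
Let $A\subseteq X$ be finite and let $k\in\N$. We claim that there are $z\in X$ and $r>0$ such that
\begin{equation}\label{approx}
\|F_{z,r}(x+te)-F_{z,r}(x)-tF_{z,r}(e)\|\leq 1/k
\end{equation}
whenever $e\in A$, $\|x\|\leq k$ and $|t|\leq k$.

Apply Lemma \ref{LemmaOneDirection} successively to the elements of $A$. By Lemma \ref{LemmaBlowup}(ii) and (iii), this produces a blow-up $G$ of $F$ with $A\subseteq E(G)$. Say $G$ is given by $\V$ and $(z_j,r_j)_{j\in J}$. If the claim were false, then for each $j$ we could choose $e_j$, $x_j$ and $t_j$ violating \eqref{approx} for $(z_j,r_j)$. Since $A$ is finite, $e_j$ equals a fixed $e\in A$ for all $j$ in a member of $\V$. With $x=(x_j)_j$ and $t=\lim_{j,\V}t_j$, we would get $\|G(x+te)-G(x)-tG(e)\|\geq1/k$. This contradicts $e\in E(G)$, and the claim follows.

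Let $I$ be the directed set of all pairs $i=(A,k)$, and choose $(z_i,r_i)$ as in the claim. Let $\U$ be an ultrafilter on $I$ containing all the final segments, and let $F'$ be the resulting blow-up. Given $e\in X$, $t\in\R$ and a bounded family $(x_i)_i$, inequality \eqref{approx} applies to $z_i$, $r_i$, $x_i$, $t$ and $e$ for all $i$ in a final segment. Taking the limit along $\U$ shows that $e\in E(F')$.
\end{proof}

\begin{remark}\label{RemSharp}
Theorem \ref{ThmEquivariant} fails for general Banach spaces. Let $F\colon\R\to L_1(\R)$ be given by $F(t)=\chi_{(-\infty,t]}-\chi_{(-\infty,0]}$. Every blow-up $F'$ of $F$ satisfies $\|F'(2)-2F'(1)\|=2$.
\end{remark}

\section{Isomorphic ultrapowers.}\label{SectionMain}

The main theorem now follows by going back and forth between a map and its inverse.

\begin{maintheorem}
Let $X$ be a superreflexive Banach space and let $Y$ be a Banach space which is coarsely equivalent to $X$, by an $(L_1,L_2)$-equivalence. Then there are an ultrafilter $\U$ and a linear isomorphism $T$ from $X_\U$ onto $Y_\U$ with $\|T\|\leq L_1$ and $\|T^{-1}\|\leq L_2$.
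\end{maintheorem}

\begin{proof}
The spaces $X$, $Y$ and all their ultrapowers are superreflexive. Let $F_0\colon X_0\to Y_0$ be the map \eqref{cone}, so that $X_0$ and $Y_0$ are ultrapowers of $X$ and $Y$. We define bi-Lipschitz bijections $F_n\colon X_n\to Y_n$ recursively, each a blow-up of the previous one.

If $n$ is even, Theorem \ref{ThmEquivariant} gives a blow-up $F_{n+1}$ of $F_n$ with
\[X_n\subseteq E(F_{n+1}).\]
If $n$ is odd, we apply Theorem \ref{ThmEquivariant} to $F_n^{-1}$ and let $F_{n+1}$ be the inverse of the map obtained. By Lemma \ref{LemmaBlowup}(i), it is a blow-up of $F_n$. By \eqref{inverseE},
\[Y_n\subseteq E(F_{n+1}^{-1})=F_{n+1}(E(F_{n+1})).\]
Lemma \ref{LemmaBlowup}(i) also gives $\Lip(F_n)\leq L_1$ and $\Lip(F_n^{-1})\leq L_2$ for all $n$.

By Lemma \ref{LemmaBlowup}(ii), the subspaces $E(F_n)$ increase, and the linear maps $F_n|_{E(F_n)}$ extend one another. Their union is a linear map $S$. By the two displayed inclusions, its domain is $\bigcup_nX_n$ and its range is $\bigcup_nY_n$. Moreover,
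\[L_2^{-1}\|x\|\leq\|Sx\|\leq L_1\|x\|\]
for every $x$ in the domain. So $S$ extends, with the same bounds, to an isomorphism between the completions $X_\infty$ and $Y_\infty$ of these unions.

By Theorem \ref{ThmKS}(ii) and (iii), we have $X\equiv X_\infty$ and $Y\equiv Y_\infty$. By Theorem \ref{ThmKS}(i), there is an ultrafilter $\V$ such that $X_\V$ is linearly isometric to $(X_\infty)_\V$. Since $Y_\V\equiv Y\equiv Y_\infty\equiv(Y_\infty)_\V$, there is an ultrafilter $\mathcal W$ such that $(Y_\V)_{\mathcal W}$ is linearly isometric to $((Y_\infty)_\V)_{\mathcal W}$. Let $\U$ be the product of these two ultrafilters. Then $X_\U$ and $Y_\U$ are linearly isometric to $(X_\infty)_\U$ and $(Y_\infty)_\U$, respectively, and the ultrapower of $S$ gives $T$.
\end{proof}

\begin{maincorollary}
Let $X$ be a separable asymptotically Hilbertian space. If $Y$ is coarsely equivalent to $X$, then $Y\oplus\ell_2$ is isomorphic to $X\oplus \ell_2$. Moreover, every Banach space which is Lipschitz isomorphic to $X\oplus\ell_2$ is linearly isomorphic to it.
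\end{maincorollary}

\begin{proof}
We first recall the form of the ultrapowers of an asymptotically Hilbertian space $Z$. Such a space is reflexive (see \cite[Chapter 14]{Pisier}), so the weak limit along $\U$ is a projection from $Z_\U$ onto $Z$. An element of its kernel has a representative in any prescribed closed subspace of finite codimension. Hence the finite-dimensional subspaces of the kernel are uniformly Euclidean, and $Z_\U\cong Z\oplus H$ for a Hilbert space $H$. In particular, $Z$ is superreflexive.

By Theorem \ref{main}, there is $\U$ with $Y_\U\cong X_\U\cong X\oplus H_1$, where $H_1$ is a Hilbert space. So $Y$ embeds isomorphically into $X\oplus H_1$, and it is therefore asymptotically Hilbertian. Thus there are a Hilbert space $H_2$ and an isomorphism $T$ from $X\oplus H_1$ onto $Y\oplus H_2$.

The space $Y$ is separable, since it lies within bounded distance of a countable set. Applying $T$ and $T^{-1}$ alternately, we find separable closed subspaces $H_i'\subseteq H_i$ with $T(X\oplus H_1')=Y\oplus H_2'$. Adding $\ell_2$ to both sides proves the first assertion.

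Now let $Y$ be Lipschitz isomorphic to $X\oplus\ell_2$. The first assertion, applied to $X\oplus\ell_2$, gives $Y\oplus\ell_2\cong X\oplus\ell_2$. By \cite{HM}, each of two Lipschitz isomorphic separable reflexive spaces is isomorphic to a complemented subspace of the other. So $Y$ contains a complemented copy of $\ell_2$, and $Y\cong Y\oplus\ell_2$.
\end{proof}

\section{Uniform slopes.}\label{SectionSlopes}

Passing to ultrapowers loses track of weakly null sequences, which we need for Theorem \ref{second}. We therefore prove a local form of the invariance argument. It says that a single large increment of a scalar function forces large increments at every point of some large ball.

\begin{defi}
Let $Z$ be a Banach space, $z,u\in Z$ and $\beta,r,s>0$. A function $h\colon Z\to\R$ has \emph{slope $\beta$ in direction $u$ on $(z,r,s)$} if
\[h(v+tu)-h(v)\geq\beta t-s\]
whenever $0\leq t\leq r$ and both $v$ and $v+tu$ belong to $B(z,r)$.
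\end{defi}

This property passes from $(z,r,s)$ to $(z',r',s')$ if $B(z',r')\subseteq B(z,r)$, $r'\leq r$ and $s'\geq s$. We call a map $h$ between Banach spaces \emph{$L$-coarse} if $\|h(z)-h(z')\|\leq L\|z-z'\|+1$ for all $z$ and $z'$.

\begin{lemma}\label{LemmaSlope}
Let $Z$ be superreflexive, $L,K\geq1$ and $\beta>0$. There is $K'\geq1$ with the following property. Suppose that $h\colon Z\to\R$ is $L$-coarse, $z\in Z$, $u\in B_Z$, $s\geq1$, $\rho\geq K's$ and
\[h(z+\rho u)-h(z)\geq2\beta\rho.\]
Then there is a ball $B(z',r')\subseteq B(z,2\rho)$ with $Ks\leq r'\leq 2\rho$ such that $h$ has slope $\beta$ in direction $u$ on $(z',r',r'/K)$.
\end{lemma}

\begin{proof}
Suppose not. For each $n\in\N$, let $h_n,z_n,u_n,s_n,\rho_n$ be a counterexample with $\rho_n\geq ns_n$. Fix a nonprincipal ultrafilter $\U$ on $\N$. As $\rho_n\to\infty$, the formula
\[H\big((v_n)_n\big)=\lim_{n,\U}\frac{h_n(z_n+\rho_nv_n)-h_n(z_n)}{\rho_n}\]
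defines an $L$-Lipschitz function on $Z_\U$. For $u=(u_n)_n$, we have $H(u)-H(0)\geq2\beta$. By Theorem \ref{ThmPreiss}, $H$ is Fr\'echet differentiable at some $v=(v_n)_n$ with $\|v\|<2$ and $H'(v)u\geq\beta$. Choose $\kappa>0$ such that $\|v\|+\kappa<2$ and
\begin{equation}\label{Frechet}
|H(v+w)-H(v)-H'(v)w|\leq\frac{\kappa}{4K}\qquad\text{whenever }\|w\|\leq\kappa.
\end{equation}

Let $z_n'=z_n+\rho_nv_n$ and $r_n'=\kappa\rho_n$. For all $n$ in a member of $\U$, we have $B(z_n',r_n')\subseteq B(z_n,2\rho_n)$ and $Ks_n\leq r_n'\leq2\rho_n$. For these $n$, the slope condition must fail on $(z'_n,r'_n,r'_n/K)$. So there are $w_n\in Z$ and $t_n\in[0,\kappa]$ with $\|w_n\|\leq\kappa$, $\|w_n+t_nu_n\|\leq\kappa$ and
\[h_n\big(z_n'+\rho_n(w_n+t_nu_n)\big)-h_n(z_n'+\rho_nw_n)<\rho_n(\beta t_n-\kappa/K).\]
Let $w=(w_n)_n$ and $t=\lim_{n,\U}t_n$. Then $H(v+w+tu)-H(v+w)\leq\beta t-\kappa/K$. By \eqref{Frechet}, the left-hand side is at least $\beta t-\kappa/(2K)$, which is a contradiction.
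\end{proof}

Once several slopes hold on the same ball, averaging over translations gives the inequality that one would have for a linear operator. For vectors $u_1,\dots,u_N$ in a Banach space, write
\[[u_1,\dots,u_N]=\max_{\eps\in\{-1,1\}^N}\Big\|\sum_{j=1}^N\eps_ju_j\Big\|.\]

\begin{lemma}\label{LemmaAverage}
Let $F\colon Z\to W$ be an $L$-coarse map between Banach spaces. Let $u_1,\dots,u_N\in B_Z$, $\psi_1,\dots,\psi_N\in B_{W^*}$, $s\geq1$ and $r\geq 6Ns/\beta$. If, for every $j$, the function $\psi_j\circ F$ has slope $\beta$ in direction $u_j$ on $(z,r,s)$, then
\[\beta N\leq 2L\,[u_1,\dots,u_N]\,[\psi_1,\dots,\psi_N].\]
\end{lemma}

\begin{proof}
Let $t=r/(2N)$, and let $z_\eps=z+t\sum_j\eps_ju_j\in B(z,r)$ for $\eps\in\{-1,1\}^N$. Write $\mathbb E$ for the average over $\eps$. Pairing the sign vectors which differ only in the $j$-th place, we get
\[\mathbb E\,\eps_j\psi_j\big(F(z_\eps)-F(z)\big)\geq\tfrac12(2t\beta-s).\]
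Summing over $j$ and using $[\psi_1,\dots,\psi_N]\leq N$, we obtain
\[N\Big(t\beta-\frac s2\Big)\leq\mathbb E\Big(\sum_j\eps_j\psi_j\Big)\big(F(z_\eps)-F(z)\big)\leq Lt\,[u_1,\dots,u_N]\,[\psi_1,\dots,\psi_N]+N.\]
Divide by $t$ and note that $(s/2+1)/t\leq3Ns/r\leq\beta/2$.
\end{proof}

\section{The space $\ell_p\oplus\ell_2$.}\label{SectionSum}

We now alternate between the two maps of a coarse equivalence, as in Section \ref{SectionMain}, with Lemma \ref{LemmaSlope} in place of Theorem \ref{ThmEquivariant}. Direct sums carry the maximum norm.

\begin{prop}\label{PropDichotomy}
Let $a,b\in(1,\infty)$, $L\geq1$ and $\alpha\in(0,1]$. Suppose that there is an $(L,L)$-equivalence $(f,g)$ between $X$ and $Y=\ell_a\oplus\ell_b$. Let $(u_n)_n\subseteq B_X$ and $(\varphi_n)_n\subseteq B_{X^*}$ be weakly null sequences with $\varphi_n(u_n)\geq\alpha$ for all $n$. Then, for every $N\in\N$, there are $n_1<\dots<n_N$ such that
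\[[u_{n_1},\dots,u_{n_N}]\geq cN^{1/a}\qquad\text{or}\qquad[\varphi_{n_1},\dots,\varphi_{n_N}]\geq cN^{1-1/b},\]
where $c=\alpha/(32L^2)$.
\end{prop}

\begin{proof}
Both $X$ and $Y$ are superreflexive. Let $\beta=\alpha/(16L)$. By a \emph{window} we mean a quadruple $(x,y,r,s)$ with $x\in X$, $y\in Y$, $r>0$, $s\geq1$,
\[\|f(x)-y\|\leq1\qquad\text{and}\qquad\|g(y)-x\|\leq1.\]
Its \emph{size} is $r/s$. By \eqref{equivalence}, the two inequalities hold if $y=f(x)$ or $x=g(y)$. A window $(x',y',r',s')$ \emph{refines} $(x,y,r,s)$ if $B(x',r')\subseteq B(x,r)$, $B(y',r')\subseteq B(y,r)$, $r'\leq r$ and $s'\geq s$.

\medskip
\noindent\textbf{Claim:} For every $K\geq1$, there is $\widetilde K\geq1$ with the following property. Given a window of size at least $\widetilde K$ and $l\in\N$, there are a refinement $(x',y',r',s')$ of size $K$ and an index $n>l$ for which one of the following holds.
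\begin{enumerate}[(A)]
\item There is $\psi\in B_{\ell_a^*}$, with finite support contained in $(l,\infty)$, such that $\psi\circ f$ has slope $\beta$ in direction $u_n$ on $(x',r',s')$.
\item There is $w\in B_{\ell_b}$, with finite support contained in $(l,\infty)$, such that $\varphi_n\circ g$ has slope $\beta$ in direction $w$ on $(y',r',s')$.
\end{enumerate}
\medskip

Let $K'\geq12/\alpha$ satisfy Lemma \ref{LemmaSlope} for both $X$ and $Y$, and set $\widetilde K=20L^2K'$. Given a window $(x,y,r,s)$ of size at least $\widetilde K$, let $\rho=r/(20L^2)$. Then $\rho\geq K's\geq12/\alpha$.

We restrict $n$ to an infinite set along which $f(x+\rho u_n)$ converges weakly, say to $\bar y$, and write
\[f(x+\rho u_n)=\bar y+\rho v_n.\]
Then $(v_n)_n$ is weakly null. By \eqref{equivalence} and the weak lower semicontinuity of the norm,
\[\|v_n\|\leq\frac{2L\rho+1}{\rho}\leq3L\qquad\text{and}\qquad\|\bar y-y\|\leq L\rho+2\leq3L\rho.\]
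Let $P$ be the projection of $Y$ onto its first summand.

\medskip
\noindent\textbf{Case 1:} $\limsup_n\|Pv_n\|\geq\alpha/(4L)=4\beta$.
\medskip

Choose $l'\geq l$ such that the restriction of $P(\bar y-f(x))$ to $(l',\infty)$ has norm less than $\beta\rho$. Since $Pv_n\to0$ coordinatewise, there is $n>l$ for which the restriction of $Pv_n$ to $(l',\infty)$ has norm greater than $3\beta$. Hence some $\psi\in B_{\ell_a^*}$ with finite support in $(l',\infty)$ satisfies
\[\psi\big(f(x+\rho u_n)-f(x)\big)\geq2\beta\rho.\]
Apply Lemma \ref{LemmaSlope} to $\psi\circ f$, and let $B(x',r')\subseteq B(x,2\rho)$ be the ball obtained. Set $s'=r'/K$ and $y'=f(x')$. We have $\|y'-y\|\leq2L\rho+2$ and $r'\leq2\rho$, so $B(y',r')\subseteq B(y,6L\rho)$. Thus $(x',y',r',s')$ is a refinement satisfying (A).

\medskip
\noindent\textbf{Case 2:} $\limsup_n\|Pv_n\|<\alpha/(4L)$.
\medskip

For $n$ large, truncating the second component of $v_n$ gives $v\in\ell_b$, with finite support in $(l,\infty)$, such that $\|v\|\leq3L$ and $\|v_n-v\|\leq\alpha/(4L)$. We fix such an $n>l$ which also satisfies $|\varphi_n(x-g(\bar y))|\leq1$. By \eqref{equivalence},
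\[\|g(\bar y+\rho v)-(x+\rho u_n)\|\leq L\rho\|v-v_n\|+2\leq\frac{\alpha\rho}4+2.\]
Let $w=v/(3L)$. As $\alpha\rho\geq12$, we get
\[\varphi_n\big(g(\bar y+3L\rho w)-g(\bar y)\big)\geq\alpha\rho-\frac{\alpha\rho}{4}-3\geq\frac{\alpha\rho}2\geq2\beta\cdot3L\rho.\]
Apply Lemma \ref{LemmaSlope} to $\varphi_n\circ g$, with $3L\rho$ in place of $\rho$. It gives a ball
\[B(y',r')\subseteq B(\bar y,6L\rho)\subseteq B(y,9L\rho).\]
Set $s'=r'/K$ and $x'=g(y')$. We have $\|x'-x\|\leq9L^2\rho+2$ and $r'\leq6L\rho$, so $B(x',r')\subseteq B(x,17L^2\rho)$. Thus $(x',y',r',s')$ is a refinement satisfying (B), and the claim is proved.

\medskip
Set $K_{2N}=6N/\beta$ and $K_{j-1}=\widetilde{K_j}$ for $j=2N,\dots,1$. Starting from the window $(0,f(0),K_0,1)$, apply the claim $2N$ times, obtaining windows of sizes $K_1,\dots,K_{2N}$. At each step, take $l$ beyond all the indices and supports chosen before. All $2N$ slope conditions hold on the last window, and at least $N$ of them are of the same kind.

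Suppose that $N$ of them are of kind (A), with indices $n_j$ and functionals $\psi_j$. These functionals have disjoint supports, so $[\psi_1,\dots,\psi_N]\leq N^{1-1/a}$. As $c=\beta/(2L)$, Lemma \ref{LemmaAverage} applied to $f$ gives the first alternative. If $N$ of them are of kind (B), with indices $n_j$ and vectors $w_j$, then $[w_1,\dots,w_N]\leq N^{1/b}$. In this case, Lemma \ref{LemmaAverage} applied to $g$ gives the second alternative.
\end{proof}

\begin{secondtheorem}
Let $p\in(1,\infty)\setminus\{2\}$ and let $X$ be coarsely equivalent to $\ell_p\oplus\ell_2$. Then $X$ has no complemented subspace isomorphic to $X_p$. If $X$ has an unconditional basis, then $X$ is isomorphic to $\ell_p\oplus\ell_2$.
\end{secondtheorem}

\begin{proof}
Let $q>2$ be the larger of $p$ and its conjugate exponent. Suppose that $X_p$ is isomorphic to a complemented subspace of $X$. Then there are operators $J\colon X_p\to X$ and $Q\colon X\to X_p$ of norm at most one with $QJ=\alpha\,\mathrm{Id}$, for some $\alpha\in(0,1]$. Let $c$ be given by Proposition \ref{PropDichotomy} for this $\alpha$, with $a=\min\{p,2\}$ and $b=\max\{p,2\}$. Fix an integer $k>1/c$. In the notation of Subsection \ref{SubsectionXp}, let
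\[(u_n,\varphi_n)=\begin{cases}(Je_{k,n},Q^*e^*_{k,n})&\text{if }p>2,\\ (Je^*_{k,n},Q^*e_{k,n})&\text{if }p<2.\end{cases}\]
In both cases, Proposition \ref{PropDichotomy} and \eqref{Xq} show that, for every $N\in\N$,
\[\max\{N^{1/q},N^{1/2}/k\}\geq cN^{1/2}\qquad\text{or}\qquad kN^{1/2}\geq cN^{1-1/q}.\]
Since $q>2$ and $1/k<c$, both inequalities fail for large $N$. This proves the first assertion.

Now assume that $X$ has an unconditional basis. The space $\ell_p\oplus\ell_2$ is isomorphic to a complemented subspace of $L_p$, and ultrapowers of $L_p$ are $L_p(\mu)$-spaces. As $X$ is separable, Theorem \ref{ThmHM} (in the form noted in Subsection \ref{SubsectionUltra}) shows that $X$ is isomorphic to a complemented subspace of $L_p$.

Let $Z=X$ if $p>2$, and $Z=X^*$ if $p<2$. Then $Z$ has an unconditional basis and is isomorphic to a complemented subspace of $L_q$. If $Z$ contained a complemented copy of $\ell_q(\ell_2)$, then $X$ would contain $\ell_p(\ell_2)$, contrary to Theorem \ref{ThmSmall}(iii). So $Z$ embeds into $\ell_q\oplus\ell_2$, by Theorem \ref{ThmSmall}(i). By Theorem \ref{ThmSmall}(ii) and duality, $X$ is isomorphic to $\ell_2$, $\ell_p$, $\ell_p\oplus\ell_2$ or $X_p$. The first two spaces are excluded by Theorem \ref{ThmSmall}(iii), and the last by the first assertion.
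\end{proof}

By this proof, a counterexample to Problem \ref{ProbSum} would have to be a complemented subspace of $L_p$ without an unconditional basis. As for Problem \ref{ProbHM}, Remark \ref{RemSharp} shows that Theorem \ref{ThmEquivariant} is not available outside the superreflexive class. The following seems to be the natural next case.

\begin{problem}
If a Banach space $X$ is uniformly homeomorphic to $\ell_1$, do $X$ and $\ell_1$ have linearly isomorphic ultrapowers?
\end{problem}

\end{document}
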